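# Scattering below the ground state for the focusing supercritical gKdV equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider $u_t+u_{xxx}+(u^{k+1})_x=0$ with $k\ge5$ an integer. For $k\ge24$ we prove that every $H^1$ solution below the ground-state threshold scatters, which is sharp. For $5\le k\le23$ we prove scattering below an explicit fraction of the threshold. We deduce asymptotic completeness of the wave operators in these regions, and scattering for nearby data in the critical Sobolev space. The main new ingredient is that Tao's monotonicity formula for the defocusing equation remains valid there.

## 1. Introduction

Let $k\ge5$ be an integer, $q=k/2$ and $s=\frac12-\frac1q=\frac{k-4}{2k}$. We study real solutions of
$$u_t+u_{xxx}+f(u)_x=0,\qquad f(u)=(q+1)u^{k+1}.\tag{1}$$
The factor $q+1$ can be removed by multiplying $u$ by a constant. For odd $k$, the map $u\mapsto-u$ reverses the sign of the nonlinearity, so both signs are covered. The scaling $u\mapsto\lambda^{1/q}u(\lambda^3t,\lambda x)$ preserves (1) and the $\dot H^s$ norm. Put
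$$M(u)=\int u^2,\qquad A(u)=\int u_x^2,\qquad E(u)=\int (u_x^2-u^{k+2}).$$
The mass $M$ and the energy $E$ are conserved. The ground state $Q=\operatorname{sech}^{1/q}(qx)$ gives the soliton $Q(x-t)$. We write $M_Q,A_Q,E_Q$ for the values at $Q$ and define the scale-invariant ratios
$$G(u)=\frac{A(u)^sM(u)^{1-s}}{A_Q^sM_Q^{1-s}},\qquad H(u)=\frac{E(u)^sM(u)^{1-s}}{E_Q^sM_Q^{1-s}}.$$
If $G\le 1$ then $E\ge0$, so $H$ is defined. Let
$$\mathcal W_\theta=\{u\in H^1:\ G(u)<1,\ H(u)<\theta\}.$$
The set $\mathcal W_1$ is the region *below the ground state*.

### Previous results

- **Small data.** Kenig, Ponce and Vega [KPV] developed the small-data theory in $\dot H^s$. Farah and Pastor [FP] proved global existence and scattering when the free evolution is small in $L_x^{5k/4}L_t^{5k/2}$, depending on $\|u_0\|_{\dot H^s}$. Extending work of Côte [C], they also constructed solutions near $t=\infty$ with a prescribed scattering state. Small-data results in critical Besov spaces are due to Molinet and Ribaud [MR] and to Strunk [S].
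- **Large data, defocusing sign, even $k$.** Scattering was proved by Dodson [D] in $L^2$ for $k=4$, and by Farah, Linares, Pastor and Visciglia [FLPV] in $H^1$ for $k>4$. Campos, Linares and Santos [CLS] recently treated fractional dispersion, and note that odd $k$ remains open. These proofs rest on Tao's monotonicity formula [T], which he proved for the defocusing sign.
- **Large data for (1).** Farah, Linares and Pastor [FLP] proved global existence in $\mathcal W_1$. The dynamics near $Q$ were studied in [Co, JLZ]. To my knowledge, scattering in $\mathcal W_1$ was known only in the perturbative regimes above. This contrasts with the Schrödinger equation [KM, DHR], which has a virial identity suited to the problem.

### New results

Define
$$\theta_k=1\quad(k\ge24),\qquad \theta_k=3^{-2/k}\Big(\frac{3k-4}{3k-12}\Big)^{s}\quad(5\le k\le23).$$
For example, $\theta_5>0.73$, $\theta_{10}>0.89$ and $\theta_{23}>0.95$. Let
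$$\|u\|_X=\|u\|_{L_x^{5k/4}L_t^{5k/2}}+\|D_x^su\|_{L_x^5L_t^{10}}$$
be the critical norm used in [FP].

**Theorem 1.** *Let $k\ge5$ and $u_0\in\mathcal W_{\theta_k}$. The solution of (1) is global, and there are $u_\pm\in H^1$ such that*
$$\lim_{t\to\pm\infty}\|u(t)-e^{-t\partial_x^3}u_\pm\|_{H^1}=0.$$
*If $H(u_0)\le\theta<\theta_k$, then $\|u\|_X\le C(k,\theta)$.*

For $k\ge24$ the threshold is optimal, since $G(Q)=H(Q)=1$ and the soliton does not scatter. For $5\le k\le23$ I do not reach the expected value $\theta_k=1$.

**Corollary 2 (asymptotic completeness).** *Each of the maps $u_0\mapsto u_\pm$ is a bijection from $\mathcal W_{\theta_k}$ onto*
$$\mathcal B=\{\phi\in H^1:\ A(\phi)^sM(\phi)^{1-s}<\theta_kE_Q^sM_Q^{1-s}\}.$$

**Corollary 3 (critical data).** *For $0<\theta<\theta_k$ there is $\epsilon=\epsilon(k,\theta)>0$ with the following property. Every $u_0\in\dot H^s$ within $\dot H^s$-distance $\epsilon$ of $\mathcal W_\theta$ generates a global solution that lies in $X$ and scatters in $\dot H^s$.*

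Since $0\in\mathcal W_\theta$, Corollary 3 contains the theorem for small data in $\dot H^s$.

### The key inequality

Let $e=u_x^2-u^{k+2}$. Smooth solutions of (1) satisfy
$$(\partial_t+\partial_x^3)(u^2)=\mathsf j_x,\qquad(\partial_t+\partial_x^3)e=\mathsf k_x,\tag{2}$$
where
$$\mathsf j=3u_x^2-(2q+1)u^{k+2},\qquad \mathsf k=3u_{xx}^2-4f'(u)u_x^2+f(u)^2.$$
Following Tao, set
$$\mathcal T(u)=\int\mathsf k-\frac{E(u)}{M(u)}\int\mathsf j .$$
When $E>0$, positivity of $\mathcal T$ says that the centre of energy moves to the left relative to the centre of mass. It vanishes at $Q$.

**Proposition 4.** *Let $0\ne u\in H^2$. Then $\mathcal T(u)>0$ in each of the following cases:*

1. *$k\ge5$ and $G(u)^q\le\frac13$;*
2. *$k\ge24$ and $u\in\mathcal W_1$.*

Tao's defocusing proof uses the Gram matrix of $u$, $u_{xx}$ and $f(u)$. We place the maximum of $u$ at the origin and add the vector $\operatorname{sgn}(x)u_x$. We combine this with a weighted form of the Bogomolny (Modica–Mortola) inequality. Theorem 1 then follows by the compactness and rigidity method of Kenig and Merle [KM], which [FLPV] used in the defocusing case.

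## 2. Variational preliminaries

Put $a_Q=\frac q{q+2}$ and $\beta_Q=\frac{q-2}{q+2}$. Then
$$A_Q=a_QM_Q,\qquad E_Q=\beta_QM_Q,\qquad 1+\beta_Q=2a_Q,\qquad 2sa_Q=\beta_Q.$$
Since $Q'^2=Q^2(1-Q^k)$, the Cauchy–Schwarz inequality gives
$$A_Q=2\int_0^1y\sqrt{1-y^k}\,dy=\int_0^1\sqrt{1-y^q}\,dy<\sqrt{\frac q{q+1}}.\tag{3}$$

The sharp Gagliardo–Nirenberg inequality [W] reads $\int|u|^{k+2}\le\frac2qG^qA$. Hence, if $G\le1$,
$$E\ge\Big(1-\frac2q\Big)A,\qquad H\ge\Phi(G):=G\Big(\frac{q-2G^q}{q-2}\Big)^s.\tag{4}$$
The function $\Phi$ is strictly increasing on $[0,1]$, with $\Phi(1)=1$. For $k\le23$ we have $\theta_k=\Phi(3^{-1/q})$. As in [FLP], it follows by continuity that $\mathcal W_\theta$ is invariant for $\theta\le1$, and that its solutions are global and bounded in $H^1$. Moreover, Proposition 4 applies to every nonzero element of $\mathcal W_{\theta_k}\cap H^2$.

Let $\mu$ be the probability measure on $[0,1]$ proportional to $\tau^{1/q-1}(1-\tau)^{1/2}d\tau$.

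**Lemma 5.** *Suppose $u\in H^1$, $u(0)=1$ and $\tau:=\max(u^k,0)\le1$. For continuous $w_1,w_2\ge0$ on $[0,1]$,*
$$\int \big[w_1(\tau)u_x^2+w_2(\tau)(1-\tau)u^2\big]dx\ \ge\ 2A_Q\int\sqrt{w_1w_2}\,d\mu .$$

*Proof.* The integrand is at least $2\sqrt{w_1w_2(1-\tau)}\,|uu_x|$. On each half-line $u$ takes every value in $(0,1)$. So the integral is at least $4\int_0^1\sqrt{(w_1w_2)(y^k)(1-y^k)}\,y\,dy$. Now substitute $\tau=y^k$ and use (3). ∎

## 3. Proof of Proposition 4

In this section norms and inner products are those of $L^2$, and $\phi^\perp$ is the component of $\phi$ orthogonal to $u$.

### 3.1 Algebraic identities

Let $\tau=\max(u^k,0)$, $g=(q+1)\tau u$ and $h=f(u)-g$. Set
$$a=\frac AM,\quad n=\frac1M\int\tau u^2,\quad n_-=\frac1M\int(\tau-u^k)u^2,\quad\beta=a-n,\quad\ell=(q+1)n.$$
For even $k$, both $h$ and $n_-$ vanish. In general $n_-\ge0$ and $gh=0$, and
$$\langle g,u\rangle=M\ell,\qquad\langle h,u\rangle=-(q+1)Mn_-,\qquad\langle u_{xx},h\rangle=-\int_{\{u^k<0\}}f'(u)u_x^2\ge0.$$
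Also $E/M=\beta+n_-$, and
$$\mathcal T=3\|u_{xx}\|^2+4\langle u_{xx},g+h\rangle+\|g\|^2+\|h\|^2-M(\beta+n_-)\big(3a-(2q+1)(n-n_-)\big).$$
Let $v=(u_{xx}+g)^\perp=u_{xx}+g-(\ell-a)u$. Expanding gives
$$\mathcal T=\mathcal T_++4\langle u_{xx},h\rangle+\|h^\perp\|^2+q^2Mn_-^2-2Mn_-\big[(q+2)a-(2q+1)n\big],\tag{5}$$
where
$$\mathcal T_+=3\|v\|^2-2\langle v,g\rangle-Mqn(2a-qn).\tag{6}$$

Let $\gamma=\frac{q+2}{q+1}<\sqrt3$ and
$$z=3v-g^\perp+\gamma h^\perp=3u_{xx}+2g+(3a-2\ell)u+\gamma h^\perp.$$
Then
$$\|z\|^2=\|3v-g^\perp\|^2+6\gamma\langle u_{xx},h\rangle-2(q+2)Mn_-(3a-2\ell)+\gamma^2\|h^\perp\|^2.$$
Comparing this with (5) and (6) yields
$$3\mathcal T\ge\|z\|^2-\|g^\perp\|^2-3Mqn(2a-qn)+3q^2Mn_-^2-(4q^2+2)Mnn_-.\tag{7}$$

If $\tau\equiv0$, then $n=0<n_-$, and (7) gives $\mathcal T>0$. Otherwise we scale, translate and, for even $k$, change sign so that
$$u(0)=1,\qquad0\le\tau\le1.$$
These operations preserve $G$, $H$ and the sign of $\mathcal T$. We keep this normalization for the rest of §3.

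### 3.2 A sufficient condition

Define
$$\xi=\frac{AM}{A_Q^2}-1,\qquad\bar n=\frac\xi{1+\xi},\qquad\bar\ell=(q+1)\bar n,\qquad V=\frac{q\xi-1}{q+1}=\frac{\bar\ell-1}{q+1-\bar\ell}.$$
Lemma 5 with optimized constant weights gives $AM(1-n)\ge A_Q^2$, that is, $n\le\bar n$. Since $AM\ge u(0)^4=1$, inequality (3) gives $0\le AM-1<V$. In particular $\xi>0$ and $\bar\ell>1$. Put
$$Y=2+3a-2\ell=2+3\beta-(2q-1)n.$$

**Lemma 6.** *Suppose that $0<\bar Y\le Y$ and*
$$\bar Y^2>V\bar n\big[2q\bar Y+(q-1)^2+(2q-1)\bar n\big].\tag{8}$$
*Then $\mathcal T>0$.*

*Proof.* Let $p=-\operatorname{sgn}(x)u_x$. Since $u(0)=1$ and $u_x(0)=0$, integration on each half-line gives
$$\langle p,u\rangle=\langle p,g\rangle=1,\qquad\langle p,u_{xx}\rangle=\langle p,h\rangle=0.$$
Thus $\langle z,p\rangle=Y+(q+2)n_-$ and $\|p^\perp\|^2=A-1/M\le V/M$. As $z\perp u$,
$$\|z\|^2\ge M\big(Y+(q+2)n_-\big)^2/V.$$
Next, $\tau\le1$ gives $\|g^\perp\|^2\le M\ell(q+1-\ell)$. We also have the identity
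$$R:=\ell(q+1-\ell)+3qn(2a-qn)=n\big[2qY+(q-1)^2+(2q-1)n\big].$$
So (7) implies
$$\frac{3\mathcal T}M\ge\frac{Y^2}V-R+n_-\Big[2(q+2)\frac YV-(4q^2+2)n\Big].$$
Dividing (8) by $\bar Y^2$ shows that it remains true with $(Y,n)$ in place of $(\bar Y,\bar n)$. Hence $Y^2/V>R$, and therefore $Y/V>2qn$. The right side above is then positive. ∎

### 3.3 Proof of case 1

The definitions of $G$ and $\xi$ give $a=G^{-q}a_Q^{1+q/2}(1+\xi)^{q/2}$. Using $G^q\le\frac13$ and minimizing $(1+\xi)^{q/2}/\xi$, we get
$$3a\ge K_q\,q\xi,\qquad K_q=\frac92\Big(\frac q{q+2}\Big)^{\frac{q+2}2}\Big(\frac q{q-2}\Big)^{\frac{q-2}2}.$$
Both powers increase with $q$, and $K_{5/2}>1.79$, $K_3>2.17$, $K_6>3$. We claim that
$$3a+2>\frac{2q^2}{q+1}\xi+(q+2)\bar n.\tag{9}$$

- If $q\ge6$, the right side is less than $3q\xi+2$.
- If $3\le q<6$, use $\bar n\le(1+\xi)/4$. The right side is less than $(\frac{12}7+\frac5{12})q\xi+2<2.14\,q\xi+2$.
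- If $q=\frac52$, use $\bar n\le(4+\xi)/9$. The right side is at most $1.63\,q\xi+2$.

This proves (9).

Let $b=\frac{q\xi}{q+1}$ and $d=V\bar n=b-\bar n$. Then $d(1+d)\le V\bar n(1+V)=Vb\le b^2$. Take $\bar Y=2+3a-2\bar\ell\le Y$. Inequality (9) says that $\bar Y>q(d+b)$. Hence $(\bar Y-qd)^2>q^2d(1+d)$, that is,
$$\bar Y^2>d(2q\bar Y+q^2).$$
Since $\bar n<1$, this implies (8).

### 3.4 Proof of case 2: using the threshold

Now $q\ge12$. Write $\varepsilon=1/q$.

We first show that $M<M_Q$. Let $u_\lambda(x)=u(\lambda x)$ and $N=\int u^{k+2}<\frac2qA$. For $\lambda\ge1$, the derivative of $E(u_\lambda)M(u_\lambda)^{(1-s)/s}$ has the sign of $2qN-4\lambda^2A$, which is negative. If $M\ge M_Q$, the choice $\lambda=M/M_Q$ therefore gives $M(u_\lambda)=M_Q$ and $E(u_\lambda)<E_Q$. But Lemma 5 gives $E(u_\lambda)+M(u_\lambda)\ge2A_Q=E_Q+M_Q$, a contradiction.

Lemma 5 also gives $(1+\beta)M\ge(1+\beta_Q)M_Q$. So
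$$c:=\beta/\beta_Q>1.$$
Set
$$\delta=c-1,\qquad\kappa=\sqrt c=e^r,\qquad\Gamma=(1+n_-/\beta)^s\ge1.$$
The hypothesis $H<1$ says that
$$\sqrt c\,A_Q/M>a_Qc^{1-\varepsilon}\Gamma.\tag{10}$$
We have $(\beta+\bar n)(1-\bar n)\ge a(1-\bar n)=A_Q^2/M^2$. The arithmetic–geometric mean inequality then gives
$$2a_Qc-\delta\bar n=(\beta+\bar n)+c(1-\bar n)\ge2a_Qc^{1-\varepsilon}\Gamma.$$
Consequently
$$\Gamma\le c^\varepsilon,\qquad q\bar n\le2a_Q\kappa\cdot\frac{1-e^{-2\varepsilon r}}{2\varepsilon r}\cdot\frac r{\sinh r}.\tag{11}$$
We will twice use the inequality $1-e^{-2y}\le2y/(1+y)$ for $y\ge0$, which is equivalent to $\tanh y\le y$.

### 3.5 The range $c\ge3$

Here $r\ge\frac12\ln3$, so $r/\sinh r\le0.9515$. By (11),
$$q\bar n\le\frac{1.903\,\kappa}{(1+2\varepsilon)(1+\varepsilon/2)},\qquad\text{and so}\quad\bar\ell\le2\kappa.\tag{12}$$

Let $m=1+\beta-q\bar n$. We claim that
$$m\ge\kappa(\kappa-1)/3.\tag{13}$$
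Since $\beta_Q\ge\frac23$, the function $\kappa^{-1}+(\beta_Q-\frac13)\kappa$ increases for $\kappa\ge\sqrt3$. Hence
$$(1+2\varepsilon)\Big(\frac m\kappa-\frac{\kappa-1}3\Big)\ge\sqrt3(1-2\varepsilon)+\frac{1+2\varepsilon}3-\frac{1.903}{1+\varepsilon/2}.$$
The right side is concave in $\varepsilon$. It exceeds $0.16$ at $\varepsilon=0$ and $0.005$ at $\varepsilon=\frac1{12}$. This proves (13).

Next, (10) and (12) give
$$1+\xi\le\frac{\beta+\bar n}{a_Q^2c^{1-2\varepsilon}}\le\kappa^{4\varepsilon}\big(1-4\varepsilon^2+1.1\varepsilon(1+2\varepsilon)\big)\le\kappa^{4\varepsilon}(1+1.1\varepsilon).$$
The last expression is convex in $\varepsilon$, so $\xi\le12\varepsilon(1.092\,\kappa^{1/3}-1)$. Using $\frac{12(q-2)}{q(q+1)}\le\frac{10}{13}$ and $\kappa^{1/3}\le1+\frac{4\kappa}{27}$, we obtain
$$\frac{q-2}{q+1}\,\xi\le0.071+\frac\kappa8.\tag{14}$$

Take $\bar Y=2+3\beta-(2q-1)\bar n=3m+\bar\ell-1$, so that $0<\bar Y\le Y$. Direct substitution shows that
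$$\bar n\big[2q\bar Y+(q-1)^2+(2q-1)\bar n\big]=\bar\ell(q+1-\bar\ell)+3(q-2)\bar n(\delta+m).$$
After division by $\bar\ell-1$, condition (8) is therefore equivalent to
$$\frac{9m^2/(\bar\ell-1)+6m-1}{3(\delta+m)}>\frac{q-2}{q+1}\,\xi.\tag{15}$$
The left side increases with $m>0$ and decreases with $\bar\ell$. By (12) and (13), it is at least
$$\frac1{4\kappa+3}\Big[\frac{\kappa^2(\kappa-1)}{2\kappa-1}+2\kappa-\frac1{\kappa-1}\Big]\ge\frac{\kappa^2/2+1.648\,\kappa-1.367}{4\kappa+3}.$$
On the other hand,
$$(4\kappa+3)(0.071+\kappa/8)=\kappa^2/2+0.659\,\kappa+0.213.$$
Since $0.989\,\kappa>1.58$ for $\kappa\ge\sqrt3$, inequality (14) implies (15). Lemma 6 gives $\mathcal T>0$.

### 3.6 The range $1<c\le3$

Put
$$P_1=(q+1)(2q+1),\quad P_2=(q+1)^2,\quad\nu=\frac{a_Q(q^2+2)}\delta,\quad\eta=\frac{(2q+1)(q-2)}{6q^2},$$
and
$$F(\tau)=\sqrt{\Big(1+\frac{P_1\tau}\nu\Big)\Big(1+\frac{P_2\tau}{\nu c}\Big)},\qquad J=\int F\,d\mu.$$

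**Lemma 7.** *For $q\ge12$ and $1<c\le3$,*
$$c^{-\varepsilon}J>1+\frac{3\delta(1+\eta\delta)^2}{(q^2+2)c}.$$

We first complete the proof of Proposition 4 using this lemma. Drop $3\|v\|^2$ from (6) and integrate by parts in $\langle v,g\rangle$. This gives
$$\frac{\mathcal T_+}{2M}\ge\frac1M\int\big[P_1\tau u_x^2+P_2\tau(1-\tau)u^2\big]-\big[P_2+(2q+1)\beta\big]n+\frac32q^2n^2.$$
Apply Lemma 5 with $w_1=\nu+P_1\tau$ and $w_2=\nu c+P_2\tau$. Use (10) together with the identities
$$a+c(1-n)=2a_Qc-\delta n,\qquad P_2+(2q+1)\beta-\nu\delta=6qa_Q(1+\eta\delta).$$
We obtain
$$\begin{aligned}\frac{\mathcal T_+}{2M}&\ge2a_Q\nu c\,(c^{-\varepsilon}\Gamma J-1)+\tfrac32q^2n^2-6qa_Q(1+\eta\delta)n\\&\ge2a_Q\nu c\,(c^{-\varepsilon}\Gamma J-1)-6a_Q^2(1+\eta\delta)^2\\&>2a_Q\nu c\,(\Gamma-1),\end{aligned}$$
where the last step is Lemma 7.

By (11), $1+n_-/\beta\le c^{\varepsilon/s}\le3$. Hence $\Gamma-1\ge s\ln(1+n_-/\beta)\ge sn_-/(2\beta)$, and so $\mathcal T_+/(2M)>\nu n_-/2$. The bracket in (5) is at most $(q+2)\beta=(q-2)c$. Therefore
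$$\frac{\mathcal T}{2M}>n_-\Big[\frac\nu2-(q-2)c\Big]\ge0,$$
because $\nu\ge q(q-2)/2\ge6(q-2)$. This proves Proposition 4. ∎

*Proof of Lemma 7.* The moments of $\mu$ satisfy
$$t_1:=\int\tau\,d\mu=\frac2{3q+2},\qquad\bar\tau:=\frac1{t_1}\int\tau^2d\mu=\frac{2q+2}{5q+2}.$$
The function $F$ is increasing, and $F''=-C/F^3$ with $C\ge0$. So $F'$ is convex, and hence so is $(F(\tau)-1)/\tau=\int_0^1F'(y\tau)\,dy$. Jensen's inequality for the measure $\tau\,d\mu/t_1$ gives
$$J-1\ge\frac{F(\bar\tau)-1}{q\rho},\qquad\rho:=\frac{\bar\tau}{qt_1}=\frac{(q+1)(3q+2)}{q(5q+2)}\in\Big[\frac35,\frac23\Big].$$
Let $\omega=3q/(q^2+2)\le\frac14$. It suffices to prove
$$\frac\kappa\delta\big(F(\bar\tau)-1\big)>\rho\,\frac{\kappa(c^\varepsilon-1)}{\varepsilon\delta}+\rho\omega\,\frac{c^\varepsilon(1+\eta\delta)^2}\kappa\tag{16}$$
for $0<r\le r_0:=\frac12\ln3$.

*Left side of (16).* Let $\alpha_i=P_i\bar\tau/(\nu\delta)$. Then
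$$\alpha_1+\alpha_2=2\rho(1+\omega),\qquad\alpha_1-\alpha_2=\bar\tau(1+\omega).$$
As $\frac25\le\bar\tau\le\frac12$, it follows that $\alpha_1(1+\alpha_2)\ge1$ and $0<1+\alpha_2-\alpha_1\le\frac35$.

Put $X_1=1+\alpha_1\delta$ and $X_2=1+(1+\alpha_2)\delta$. Then $\kappa F(\bar\tau)=\sqrt{X_1X_2}\ge c$. The elementary inequality
$$\sqrt{X_1X_2}\ge\frac{X_1+X_2}2-\frac{(X_1-X_2)^2}{8\sqrt{X_1X_2}}$$
now gives
$$\begin{aligned}\frac\kappa\delta\big(F(\bar\tau)-1\big)&\ge\rho(1+\omega)+\tfrac12\tanh\tfrac r2-0.045(1-e^{-2r})\\&\ge\rho(1+\omega)+r\Big(\frac14-\frac{r^2}{48}-\frac{0.09}{1+r}\Big).\end{aligned}$$

*Right side of (16).* Since $2\varepsilon r\le r/6<0.1$,
$$\frac{\kappa(c^\varepsilon-1)}{\varepsilon\delta}=\frac{e^{2\varepsilon r}-1}{2\varepsilon r}\cdot\frac r{\sinh r}\le\frac{1+0.09r}{1+r^2/6}\le1+r\Big(0.09-\frac r6\Big)_+.$$
Also $\eta\le\frac13-\frac\varepsilon2$, and $\ln(1+\delta)\le\delta/(1+\delta/3)$ for $0\le\delta\le2$. Together these give $c^\varepsilon(1+\eta\delta)^2\le(1+\delta/3)^2$. Hence
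$$\frac{c^\varepsilon(1+\eta\delta)^2}\kappa\le1+\varphi(r),\qquad\varphi(r):=\frac{8\cosh r+e^{3r}}9-1.$$

*Comparison.* Since $\rho\le\frac23$ and $\rho\omega\le\frac16$, inequality (16) follows from
$$\frac14-\frac{r^2}{48}-\frac{0.09}{1+r}>\frac23\Big(0.09-\frac r6\Big)_++\frac{\varphi(r)}{6r}.$$
The left side is concave. The right side is convex, because $\varphi(r)/r$ has nonnegative Taylor coefficients. So it is enough to check the endpoints. At $r=0$ the left side is $0.16$ and the right side is below $0.12$. At $r=r_0$ we have $\varphi(r_0)=\frac{25}{9\sqrt3}-1$; the left side exceeds $0.185$ and the right side is below $0.184$. ∎

## 4. Reduction to a compact solution

### 4.1 Perturbation theory

Write $Z(I)=L_x^5L_t^{10}(\mathbb R\times I)$ and $Z=Z(\mathbb R)$. We use two standard facts; see [KPV], [FLP, Theorem 1.1] and [FP, §2].

First, (1) is locally well posed in $H^1$. The existence time depends only on the norm of the data, $u,u_x\in Z(I)$ on compact intervals, and higher Sobolev regularity persists.

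Second, if $w_t+w_{xxx}=\Psi_x$ on an interval $I\ni t_0$, then
$$\|w\|_{L^\infty_IL^2_x}+\|w\|_{Z(I)}\le C\big(\|w(t_0)\|_{L^2}+\|\Psi\|_{L_x^1L_I^2}\big).\tag{17}$$

By Hölder's inequality, a product of five functions in $Z(I)$ lies in $L^1_xL^2_I$. By Minkowski's inequality, $\sum_j\|w\|_{Z(I_j)}^{10}\le\|w\|_{Z(I)}^{10}$ for any partition of $I$. So if $\|w\|_{Z(I)}\le L$, then $I$ splits into $C(L,\epsilon)$ intervals on which the norm is at most $\epsilon$.

**Lemma 8.** *Fix $B$. Let $u,u_i$ be global solutions of (1), and suppose that $u,u_i,\tilde u$ have $L^\infty_tH^1_x$ norms at most $B$.*

*(a) There is $\eta_0=\eta_0(B)>0$ such that $\|u\|_{L^\infty(I\times\mathbb R)}\le\eta_0$ implies $\|u\|_{Z(I)}\le2CB$.*

*(b) If $\|u\|_Z\le L$, then $\|u_x\|_Z\le C(B,L)$ and $u$ scatters in $H^1$.*

*(c) Suppose $\tilde u_t+\tilde u_{xxx}+f(\tilde u)_x=\Psi_x$ on $I\ni t_0$, and $\|\tilde u\|_{Z(I)}\le L$. If $\|u(t_0)-\tilde u(t_0)\|_{L^2}+\|\Psi\|_{L^1_xL^2_I}\le\epsilon(B,L)$, then $\|u\|_{Z(I)}\le L+1$.*

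*(d) If $\|u_i\|_Z\le L$ and $u_i(0)\rightharpoonup0$ in $H^1$, then $u_i\to0$ locally uniformly on $\mathbb R^2$.*

*Proof.* (a) On compact subintervals $I'$, (17) gives $\|u\|_{Z(I')}\le CB+C'\eta_0^{k-4}\|u\|_{Z(I')}^5$. A continuity argument concludes.

(b) We have $\|u_x\|_{Z(I')}\le CB+C_B\|u\|_{Z(I')}^4\|u_x\|_{Z(I')}$, and subdivision bounds $\|u_x\|_Z$. Thus $f(u)$ and $f(u)_x$ lie in $L^1_xL^2_t$. By (17), $e^{t\partial_x^3}u(t)$ is Cauchy in $H^1$ as $t\to\pm\infty$.

(c) For $w=u-\tilde u$ we have $|f(u)-f(\tilde u)|\le C_B(|\tilde u|^4+|w|^4)|w|$. Split $I$ into intervals on which $\tilde u$ is small in $Z$. Apply (17) and a continuity argument on each interval in turn.

(d) The sequence is bounded in $L^\infty H^1$, and its time derivatives are bounded in $L^\infty H^{-2}$. So it is equicontinuous. Any locally uniform subsequential limit $w$ lies in $L^\infty H^1\cap Z$ and solves (1) with $w(0)=0$. On an interval $I$ at whose endpoint $w$ vanishes, (17) gives $\|w\|_{Z(I)}\le C_B\|w\|_{Z(I)}^5$. Subdivision shows that $w=0$. ∎

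### 4.2 The minimal solution

Let
$$S(u)=\frac{E(u)+M(u)}{E_Q+M_Q}=s\frac{E(u)}{E_Q}+(1-s)\frac{M(u)}{M_Q}.$$
On $\{G<1\}$ we have $S\ge H$, and equality can be arranged by rescaling. By (4), we also have $S\gtrsim\|u\|_{H^1}^2$ there.

For $0\le\sigma<1$ let $\mathcal S_\sigma=\{G<1,\ S\le\sigma\}$. On this set $G\le\Phi^{-1}(\sigma)<1$, so it is closed and invariant. Let $B$ be twice a common $H^1$ bound for these sets, and let $\eta_0=\eta_0(B)$. Define
$$\Lambda(\sigma)=\sup\{\|u\|_Z:u(0)\in\mathcal S_\sigma\},\qquad\sigma_*=\sup\{\sigma<\theta_k:\Lambda(\sigma)<\infty\}.$$
**Assume, for a contradiction, that $\sigma_*<\theta_k$.**

**Lemma 9.** *Let $u_i$ be solutions with $u_i(0)\in\mathcal S_{\sigma_i}$ and $\sigma_i\to\sigma_*$. Suppose that $\|u_i\|_Z\to\infty$, infinite values being allowed, and that $\inf_i|u_i(0,0)|>0$. Then a subsequence of $u_i(0)$ converges in $H^1$.*

*Proof.* Pass to a subsequence with $u_i(0)\rightharpoonup\phi\ne0$, and let $r_i=u_i(0)-\phi$. Then $r_i\to0$ weakly and locally uniformly. So each of $M$, $A$ and $S$, evaluated at $u_i(0)$, equals the sum of its values at $\phi$ and $r_i$, up to $o(1)$. In particular $G(\phi)<1$, and $G(r_i)<1$ for large $i$.

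Suppose $\|r_i\|_{H^1}$ stays bounded below along a subsequence. Then $\phi,r_i\in\mathcal S_{\sigma'}$ for some $\sigma'<\sigma_*$ and all large $i$. The solutions $w,w_i$ with data $\phi,r_i$ have $Z$ norms at most $\Lambda(\sigma')<\infty$. Their sum solves (1) with error $\Psi_i=f(w+w_i)-f(w)-f(w_i)$, and
$$|\Psi_i|\lesssim|ww_i|(|w|^3+|w_i|^3),\qquad\text{so}\quad\|\Psi_i\|_{L^1_xL^2_t}\lesssim\|ww_i\|_{L_x^{5/2}L_t^5}.$$
The last norm tends to zero: approximate $w$ in $Z$ by bounded compactly supported functions and use Lemma 8(d). Lemma 8(c) then bounds $\|u_i\|_Z$, a contradiction. ∎

**Lemma 10.** *There are a nonzero solution $u$ with values in $\mathcal S_{\sigma_*}$ and a Lipschitz function $y$ such that $\{u(t,\cdot+y(t)):t\ge0\}$ is precompact in $H^1$.*

*Proof.* Choose $\sigma_i\downarrow\sigma_*$ and solutions $u_i$ in $\mathcal S_{\sigma_i}$ with $\|u_i\|_Z\to\infty$. By Lemma 8(a), we may translate in space and time so that $|u_i(0,0)|\ge\eta_0$. Lemma 9 gives a limit of the data. Its solution $u$ satisfies $|u(0,0)|\ge\eta_0$, and $\|u\|_Z=\infty$ by Lemma 8(c). Using the symmetry $(t,x)\mapsto(-t,-x)$, we may assume $\|u\|_{Z([0,\infty))}=\infty$.

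We claim that $\inf_{t\ge0}\|u(t)\|_{L^\infty}>0$. Suppose instead that $\|u(t_i)\|_{L^\infty}\to0$. Let $t_i'$ be the last time in $[0,t_i]$ at which $\|u(t)\|_{L^\infty}=\eta_0$. By Lemma 9, suitable translates of $u(t_i')$ converge along a subsequence to some $\phi\ne0$. Let $w$ be the solution with data $\phi$.

If $t_i-t_i'$ has a finite limit point $T$, then $w(T)=0$, contradicting conservation of mass. Otherwise $|w|\le\eta_0$ for all $t\ge0$. Lemma 8(a) and (c) then give $u\in Z([t_i',\infty))$ for large $i$, again a contradiction. This proves the claim.

Let $x(t)$ maximize $|u(t,\cdot)|$. By the claim and Lemma 9, the set $\{u(t,\cdot+x(t)):t\ge0\}$ is precompact. So is its image under the flow for times in $[0,1]$. Hence, for some $R_0$ and all $0\le t\le t'\le t+1$, each of the intervals of radius $R_0$ about $x(t)$ and $x(t')$ contains more than half the mass of $u(t')$. This forces $|x(t')-x(t)|\le2R_0$. Take $y$ to be the piecewise linear interpolant of $x$ at the integers. ∎

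## 5. Proof of Theorem 1

Let $\mathcal K$ be the compact closure of the orbit in Lemma 10. Its elements lie in $\mathcal W_{\theta_k}$ and have the same mass $M>0$ and the same energy $E$. Put $\beta_0=E/M$. For $\phi\in\mathcal K$ define
$$\mathcal T_R(\phi)=3\int_{-R}^R\phi_{xx}^2+\int\big(f(\phi)^2-4f'(\phi)\phi_x^2-\beta_0\,\mathsf j(\phi)\big),$$
with value $+\infty$ if $\phi\notin H^2(-R,R)$.

Each $\mathcal T_R$ is lower semicontinuous in the $H^1$ topology. As $R\to\infty$, it increases to $\mathcal T(\phi)$ if $\phi\in H^2$, and to $+\infty$ otherwise. By Proposition 4, the increasing open sets $\{\mathcal T_R>1/R\}$ cover $\mathcal K$. So there is $\epsilon_0>0$ such that
$$\mathcal T_R\ge2\epsilon_0\quad\text{on }\mathcal K\text{ for all large }R.\tag{18}$$

Choose $\chi\in C_c^\infty$ with $0\le\chi\le1$ and $\chi=1$ on $[-1,1]$. Set $\chi_R(x)=\chi(x/R)$ and $\psi_R(x)=\int_0^x\chi_R$. Define
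$$I(t)=\int\psi_R(x-y(t))\,(e-\beta_0u^2)\,dx,$$
so that $|I(t)|\le CR$. For smooth solutions, (2) gives
$$-I'(t)=\int\chi_R\,(\mathsf k-\beta_0\mathsf j)+\int\big(y'\chi_R-\chi_R''\big)(e-\beta_0u^2),$$
where the cutoffs are evaluated at $x-y(t)$.

Approximate $u$ in $C([0,T];H^1)$ by smooth solutions, keeping $y$ and $\beta_0$ fixed, and integrate this identity in time. Every term converges except possibly $3\iint\chi_Ru_{xx}^2$. To that term we apply lower semicontinuity and Fatou's lemma.

By compactness of $\mathcal K$, the $H^1$ norm of $u(t)$ on $\{|x-y(t)|>R\}$ tends to zero as $R\to\infty$, uniformly in $t$. Moreover $\int(e-\beta_0u^2)=0$ and $y'$ is bounded. Therefore
$$I(0)-I(T)\ge\int_0^T\big[\mathcal T_R\big(u(t,\cdot+y(t))\big)-o_R(1)\big]dt,$$
with $o_R(1)$ uniform in $t$. For a fixed large $R$, (18) gives $2CR\ge\epsilon_0T$ for all $T$. This is impossible, so $\sigma_*=\theta_k$.

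Now let $G(u_0)<1$ and $H(u_0)\le\theta<\theta_k$. Rescale so that $S(u_0)=H(u_0)$. Then $\|u\|_Z\le\Lambda(\theta)<\infty$, and Lemma 8(b) gives scattering and a bound for $\|u_x\|_Z$. Finally,
$$\|u\|_{L_x^{5k/4}L_t^{5k/2}}^k\le\|u\|_{L^\infty}^{k-4}\|u\|_Z^4,\qquad\|D^s_xu\|_Z\lesssim\|u\|_Z+\|u_x\|_Z.$$
The second bound follows from $D^su(x)=C_s\int(u(x)-u(x+x'))|x'|^{-1-s}dx'$ and Minkowski's inequality. As the $X$ norm is scale invariant, $\|u\|_X\le C(k,\theta)$. ∎

## 6. Proofs of the corollaries

*Proof of Corollary 2.* By symmetry it suffices to treat $u_+$. For $\phi\in H^1$, dispersion and density give $\|e^{-t\partial_x^3}\phi\|_{L^{k+2}}\to0$. So a solution that scatters to $\phi$ satisfies
$$M(u)=M(\phi),\qquad E(u)=A(\phi),\qquad G(u(t))\to G(\phi).\tag{19}$$
In particular $u_+\in\mathcal B$ whenever $u_0\in\mathcal W_{\theta_k}$.

Conversely, let $\phi\in\mathcal B$ and let $\epsilon>0$ be small. Choose $T$ so that the $Z([T,\infty))$ norms of the free evolutions of $\phi$ and $\phi_x$ sum to at most $\epsilon$. As in [C, FP], consider on $[T,\infty)$ the map
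$$u\mapsto e^{-t\partial_x^3}\phi+\partial_x\int_t^\infty e^{-(t-t')\partial_x^3}f(u(t'))\,dt'.$$
By (17), it is a contraction for the $Z([T,\infty))$ metric on the set
$$\big\{\|u\|_{L^\infty H^1}\le\|\phi\|_{H^1}+1,\ \ \|u\|_{Z([T,\infty))}+\|u_x\|_{Z([T,\infty))}\le2\epsilon\big\}.$$
Its fixed point scatters to $\phi$ in $H^1$. Since $G(\phi)<\beta_Q^s<1$, (19) shows that $u(t)\in\mathcal W_{\theta_k}$ for large $t$. So $u$ is global and $u(0)\in\mathcal W_{\theta_k}$.

Finally, two solutions in $\mathcal W_{\theta_k}$ with the same scattering state both lie in the above set for large $T$, by §5. Hence they coincide. ∎

*Proof of Corollary 3.* By [FP, §§2–3], on any time interval, solutions of $w_t+w_{xxx}=\Psi_x$ satisfy
$$\|w\|_{L^\infty\dot H^s}+\|w\|_X\lesssim\|w(t_0)\|_{\dot H^s}+\|D_x^s\Psi\|_{L^1_xL^2_t},$$
and $\|D_x^s(u^{k+1})\|_{L^1_xL^2_t}\lesssim\|u\|_X^{k+1}$. Polarizing the second estimate gives
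$$\|D_x^s(f(u_1)-f(u_2))\|_{L^1_xL^2_t}\lesssim(\|u_1\|_X+\|u_2\|_X)^k\|u_1-u_2\|_X.$$

Let $\tilde u$ be a solution with data in $\mathcal W_\theta$. By Theorem 1, $\mathbb R$ splits into at most $C(k,\theta)$ intervals on which $\|\tilde u\|_X$ is below a small constant depending only on $k$. On each interval, the equation for $u-\tilde u$ with small $\dot H^s$ data is solved by contraction. The $\dot H^s$ norm of the difference grows by at most a fixed factor per interval. For $\epsilon$ small we can therefore iterate over all the intervals and obtain a global solution $u\in X$. Then $D_x^sf(u)\in L^1_xL^2_t$, which gives scattering in $\dot H^s$. ∎

## References

[C] R. Côte, *Large data wave operator for the generalized Korteweg–de Vries equations*, Differential Integral Equations 19 (2006).

[CLS] L. Campos, F. Linares, T. S. R. Santos, *Large data scattering for the defocusing k-dispersion generalized Benjamin–Ono equation in the energy space*, arXiv:2606.06463.

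[Co] V. Combet, *Construction and characterization of solutions converging to solitons for supercritical gKdV equations*, arXiv:0907.5486.

[D] B. Dodson, *Global well-posedness and scattering for the defocusing, mass-critical generalized KdV equation*, Ann. PDE 3 (2017).

[DHR] T. Duyckaerts, J. Holmer, S. Roudenko, *Scattering for the non-radial 3D cubic nonlinear Schrödinger equation*, Math. Res. Lett. 15 (2008).

[FLP] L. G. Farah, F. Linares, A. Pastor, *The supercritical generalized KdV equation: global well-posedness in the energy space and below*, Math. Res. Lett. 18 (2011).

[FLPV] L. G. Farah, F. Linares, A. Pastor, N. Visciglia, *Large data scattering for the defocusing supercritical generalized KdV equation*, Comm. Partial Differential Equations 43 (2018).

[FP] L. G. Farah, A. Pastor, *On well-posedness and wave operator for the gKdV equation*, Bull. Sci. Math. 137 (2013).

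[JLZ] J. Jin, Z. Lin, C. Zeng, *Dynamics near the solitary waves of the supercritical gKdV equations*, arXiv:1804.07664.

[KM] C. E. Kenig, F. Merle, *Global well-posedness, scattering and blow-up for the energy-critical, focusing, non-linear Schrödinger equation in the radial case*, Invent. Math. 166 (2006).

[KPV] C. E. Kenig, G. Ponce, L. Vega, *Well-posedness and scattering results for the generalized Korteweg–de Vries equation via the contraction principle*, Comm. Pure Appl. Math. 46 (1993).

[MR] L. Molinet, F. Ribaud, *On the Cauchy problem for the generalized Korteweg–de Vries equation*, Comm. Partial Differential Equations 28 (2003).

[S] N. Strunk, *Well-posedness for the supercritical gKdV equation*, arXiv:1209.5206.

[T] T. Tao, *Two remarks on the generalised Korteweg–de Vries equation*, Discrete Contin. Dyn. Syst. 18 (2007).

[W] M. I. Weinstein, *Nonlinear Schrödinger equations and sharp interpolation estimates*, Comm. Math. Phys. 87 (1983).
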